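\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\PO}{\mathcal P_\Omega}
\newcommand{\Rmax}{R_{\max}}
\newcommand{\Rgen}{R_{\mathrm{gen}}}
\newcommand{\Smax}{R^{\mathrm{sym}}_{\max}}
\newcommand{\Sgen}{R^{\mathrm{sym}}_{\mathrm{gen}}}
\newcommand{\GNTD}{\texttt{GNTD}}

\begin{document}

\title{GNTD: A Gauss--Newton algorithm that decomposes\\ every tensor at nearly the generic rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The largest rank of an $n\times n\times n$ tensor has long been known to lie between $n^2/3$ and $n^2/2+O(n)$. We prove that it equals $n^2/3+\Theta(n)$, over both the real and the complex numbers. More generally, for every fixed order $d\ge3$, the maximum rank of ordinary and of symmetric tensors is $1+O(1/n)$ times the generic rank. The proof is an algorithm, \GNTD, which takes minimal norm Gauss--Newton steps and converges quadratically to an exact decomposition of any input tensor. Its main ingredient is a starting point that contributes nothing to the fitted entries, has a surjective Jacobian, and uses almost no more terms than a parameter count requires.
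\end{abstract}

\section{Introduction}

Tensor rank is a basic measure of complexity in several fields. It counts the multiplications in a bilinear algorithm, the components in a multiway data model, and the product states needed to express an entangled state \cite{BCS97,BFZ24}. For matrices, a generic matrix has the largest possible rank. For tensors this is false, and the largest possible rank is known only in special formats.

Specifically, let $\F$ be $\mathbb R$ or $\mathbb C$. The rank of $T\in\F^{n_1}\otimes\dots\otimes\F^{n_d}$ is the least $r$ for which
\begin{equation}\label{eq:cp}
T=\sum_{i=1}^r z_{i,1}\otimes\dots\otimes z_{i,d},\qquad z_{i,l}\in\F^{n_l}.
\end{equation}
Let $\Rmax(n_1,\dots,n_d)$ be the largest rank over $\F$ in this format, and let $\Rgen(n_1,\dots,n_d)$ be the rank of a generic complex tensor. The symmetric, or Waring, rank of a form of degree $d$ in $n$ variables is the least number of $d$-th powers of linear forms of which it is a linear combination. We denote its maximum and generic values by $\Smax(n,d)$ and $\Sgen(n,d)$. Counting parameters gives, over both fields,
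\begin{equation}\label{eq:lower}
\Rmax\ge\Rgen\ge\frac{n_1\cdots n_d}{n_1+\dots+n_d-d+1},\qquad
\Smax\ge\Sgen\ge\frac1n\binom{n+d-1}{d}.
\end{equation}

The generic rank is well understood. Following work of Strassen \cite{Str83}, Lickteig \cite{Lic85} proved that $\Rgen(n,n,n)=\lceil n^3/(3n-2)\rceil$ for $n\ne3$. Alexander and Hirschowitz \cite{AH95} determined $\Sgen$, and the count in \eqref{eq:lower} is asymptotically correct for cubic formats of every order $d\ge3$ \cite{AOP09,BC23}.

Much less is known about the maximum rank. The existing upper bounds come from two kinds of arguments. The first kind is explicit elimination. For $n\times n\times n$ tensors it gave Howell's bound $\lceil 3n^2/4\rceil$ \cite{How78}, and then the bound $n^2/2+O(n)$ of Atkinson, Stephens and Lloyd \cite{AS79,AL80}; see \cite{SMS10} for the real case. Inductive bounds for forms appear in \cite{Jel14,BD17}. The second kind is geometric. Blekherman and Teitler \cite{BT15} wrote an arbitrary tensor as a difference of two tensors of generic rank, and concluded that the maximum rank is at most twice the generic one. This was later improved by an additive constant \cite{BHMT18}.

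Both kinds of bounds miss \eqref{eq:lower} by a constant factor. For three-way tensors the factor is $3/2$, and to our knowledge it has not been reduced since 1980. The factor cannot be removed in every regime: for binary and ternary forms of large degree, the true ratios are $2$ and $3/2$ \cite{DeP16}. The problem we address is therefore: \textit{as the dimension grows, can a tensor have rank larger than the generic rank by a constant factor?}

We show that it cannot. Our tool is the idea behind \texttt{GNMR}, the low rank matrix recovery algorithm of Zilber and Nadler \cite{ZN22}. They linearize the product $UV^\top$ in both factors at once, and take the minimal norm solution of the resulting rank deficient least squares problem. That solution is no longer than a multiple of the current residual, so the discarded product $\Delta U\Delta V^\top$ is quadratically small. In \cite{ZN22} this recovers a planted matrix from a nearby initial guess. We use the same step to prove that a decomposition exists, starting from a point that knows nothing about the target except its norm.

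Section~\ref{sec:alg} describes the resulting algorithm, \GNTD{} (Gauss--Newton Tensor Decomposition). Section~\ref{sec:results} states our results. Theorems~\ref{thm:main} and~\ref{thm:sym} determine the maximum rank and the maximum Waring rank up to the second order term. Theorem~\ref{thm:alg} shows that the decompositions are computed efficiently, and Theorem~\ref{thm:order} treats growing order. The central proof is in Section~\ref{sec:proof}, and the remaining ones are in the appendices.

\medskip\noindent
{\bf Notation.} We write $[s]=\{1,\dots,s\}$. Standard basis vectors are $e_1,e_2,\dots$. The symbol $\|\cdot\|$ denotes the Euclidean (Frobenius) norm of vectors and tensors, and the operator norm of linear maps. For a surjective linear map $J$ we put $\sigma_{\min}(J)=1/\|J^\dagger\|$, where $J^\dagger$ is the pseudoinverse. Except in Section~\ref{sec:order} and its proofs, implicit constants may depend on the order $d$ and on the integers $p_1,\dots,p_d$ introduced below.

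\section{Description of \GNTD}\label{sec:alg}

Collect the factors in \eqref{eq:cp} into one vector $Z$, and let $\Phi(Z)$ be the right hand side of \eqref{eq:cp}. We will fit only part of the tensor, so consider an equation $F(Z)=b$, where $F$ is $\Phi$ followed by a linear map. Expanding $F(Z+\Delta)$ and discarding all terms of degree at least two in $\Delta$ leaves $F(Z)+J(Z)\Delta$, where $J$ is the Jacobian. The iteration is
\begin{equation}\label{eq:GN}
Z_{t+1}=Z_t+\Delta_t,\qquad
\Delta_t=\text{the minimal norm minimizer of }\|F(Z_t)+J(Z_t)\Delta-b\|.
\end{equation}
For $d=2$ this is the updating variant of \texttt{GNMR}. We start it from a point of the following kind.

\begin{definition}[null start]
A point $Z_0$ is a \emph{null start} for $F$ if $F(Z_0)=0$ and $J(Z_0)$ is surjective.
\end{definition}

Multiplying a null start by a large number enlarges the Jacobian and leaves the residual unchanged. As Lemma~\ref{lem:GN} shows, this brings any target into the basin of attraction. An obvious null start consists of a generic decomposition together with its negative, and it reproduces the bound $2\Rgen$ of \cite{BT15}. The same scaling and doubling appear in the lazy training of neural networks \cite{COB19} and in bounds on their memory capacity \cite{MT24}. Our contribution is a null start that needs no doubling.

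\medskip\noindent
{\bf Blocks.} Fix $d\ge3$ and positive integers $p_1,\dots,p_d$, and consider the format $p_1n\times\dots\times p_dn$. Put
\begin{equation}\label{eq:params}
\mu=(p_1+p_2)(p_1+\dots+p_d),\qquad m_l=\mu p_l,\qquad Q=m_1\cdots m_d,\qquad k=\frac{Q}{m_1+\dots+m_d}.
\end{equation}
These are integers that do not depend on $n$. In the $n\times n\times n$ case, $\mu=m_l=6$ and $k=12$. After padding the tensor with zeros we may assume $n=s\mu$ for an integer $s\ge d$.

Cut the $l$-th index range into $s$ segments of length $m_l$. For $a\in\F^{m_l}$ and $w\in[s]$, let $a^{[w]}\in\F^{sm_l}$ equal $a$ on segment $w$ and vanish elsewhere. The tensor is cut into blocks of format $m_1\times\dots\times m_d$, indexed by $v\in[s]^d$. Call block $v$ \emph{regular} if $v_1,\dots,v_d$ are distinct. Let $\Omega$ be the set of entries in regular blocks, and let $\PO$ be the orthogonal projection onto the tensors supported on $\Omega$. We apply \eqref{eq:GN} with $F=\PO\Phi$ and $b=\PO T$, regarding $F$ as a map into these tensors.

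\medskip\noindent
{\bf Initialization.} For every ordered tuple $u=(u_1,\dots,u_{d-1})$ of distinct elements of $[s]$, the point $Z_0$ has $k$ terms of the form
\begin{equation}\label{eq:init}
a_1^{[u_1]}\otimes\dots\otimes a_{d-1}^{[u_{d-1}]}\otimes\Bigl(c_1^{[u_1]}+\dots+c_{d-1}^{[u_{d-1}]}\Bigr),
\qquad a_l\in\F^{m_l},\quad c_l\in\F^{m_d}.
\end{equation}
Each term has its own vectors $a_l,c_l$. All their entries are independent and uniform on $[H]$, where $H=dQs^{d+1}$. The number of terms is
\begin{equation}\label{eq:r1}
r_1=k\,s(s-1)\cdots(s-d+2)\le ks^{d-1}=\frac{p_1\cdots p_d}{p_1+\dots+p_d}\,n^{d-1}.
\end{equation}
The support pattern in \eqref{eq:init} holds only at the start. The iteration is free to change every entry of every factor.

\medskip\noindent
{\bf Patching.} The entries outside $\Omega$ are handled directly. For each pair of modes $l<l'$, fix a third mode $l''$. Consider the coordinate lines in direction $l''$ whose fixed indices in modes $l$ and $l'$ lie in segments with the same number. There are $s^{d-2}Q/m_{l''}$ of them. Over all pairs, these lines cover exactly the complement of $\Omega$. Assign each entry outside $\Omega$ to one line through it. A tensor supported on a line has rank at most one, so any tensor that vanishes on $\Omega$ is thereby split into at most
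\begin{equation}\label{eq:r2}
r_2=\binom d2\frac{Q}{\min_l m_l}\,s^{d-2}=O(n^{d-2})
\end{equation}
rank-one terms, which depend linearly on it. Algorithm~\ref{alg:GNTD} combines the three steps.

\begin{algorithm}[t]
\caption{\GNTD}\label{alg:GNTD}
\SetKwInOut{Input}{input}\SetKwInOut{Output}{output}
\Input{a nonzero tensor $T$, a number of iterations $t$, the constant $c$ of Theorem~\ref{thm:alg}}
\Output{a tensor $\hat T_t$, written as a sum of $r_1+r_2$ terms of rank at most one}
draw $Z_0$ as in \eqref{eq:init} and multiply it by $\lambda=(n^c\|T\|)^{1/d}$\;
perform $t$ steps of \eqref{eq:GN} with $F=\PO\Phi$ and $b=\PO T$\;
split $E_t=(I-\PO)(T-\Phi(Z_t))$ along the patching lines\;
\Return{$\hat T_t=\Phi(Z_t)+E_t$}
\end{algorithm}

\section{Theoretical results for \GNTD}\label{sec:results}

All results hold over both $\mathbb R$ and $\mathbb C$. Table~\ref{tab} compares them with the best earlier bounds known to us.

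\begin{table}[t]
\centering
\caption{Leading terms of bounds on the maximum rank. In the last row $N=\binom{n+d-1}{d}$.}\label{tab}
\begin{tabular}{|l c c c|}
\hline
Format & Lower bound & Earlier upper bound & This work\\
\hline\hline
$n\times n\times n$ & $n^2/3$ & $n^2/2$ \cite{AS79,AL80} & $n^2/3$\\
$n\times\dots\times n$, fixed order $d\ge4$ & $n^{d-1}/d$ & $2n^{d-1}/d$ \cite{BT15} & $n^{d-1}/d$\\
$2\times\dots\times2$, order $d\to\infty$ & $2^d/d$ & $2^{d+1}/d$ \cite{BT15} & $2^d/d$\\
\hline
forms of fixed degree $d\ge3$ & $n^{d-1}/d!$ & $2n^{d-1}/d!$ \cite{BT15} & $n^{d-1}/d!$\\
forms in $n\ge4$ variables, $d\to\infty$ & $N/n$ & $2N/n$ \cite{BT15} & $N/(n-1)$\\
\hline
\end{tabular}
\end{table}

\subsection{The maximum rank of tensors}

\begin{theorem}[Maximum rank]\label{thm:main}
Fix $d\ge3$ and positive integers $p_1,\dots,p_d$. Then, as $n\to\infty$,
\[
\Rmax(p_1n,\dots,p_dn)=\frac{p_1\cdots p_d}{p_1+\dots+p_d}\,n^{d-1}+\Theta(n^{d-2}).
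\]
In particular $\Rmax(n,n,n)=n^2/3+\Theta(n)$. If $6$ divides $n$, then $\Rmax(n,n,n)\le n^2/3+16n$.
\end{theorem}

In the language of algebraic complexity, any $n$ bilinear forms in two sets of $n$ variables can be computed by a bilinear algorithm with $n^2/3+O(n)$ multiplications.

The theorem also bears on real typical ranks, which are the ranks attained on sets of positive measure. All of them lie between $\Rgen$ and the real maximum rank \cite{BT15}. Hence any two typical ranks in the above format differ by $O(n^{d-2})$.

The second guarantee is algorithmic.

\begin{theorem}[Quadratic convergence]\label{thm:alg}
There is a constant $c=c(p_1,\dots,p_d)$ such that, with probability at least $1-1/s$ over the initialization, the following holds for all $T\neq0$ simultaneously. The output of Algorithm~\ref{alg:GNTD} satisfies
\[
\|\hat T_t-T\|\le4^{\,1-2^t}\|T\|,\qquad t=0,1,2,\dots
\]
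Each of its $r_1+r_2$ terms has norm at most $n^{O(1)}\|T\|$, uniformly in $t$. As $t\to\infty$ the terms converge to an exact decomposition of $T$.
\end{theorem}

An iteration is one linear least squares problem of polynomial size. Relative error $\epsilon$ is therefore reached in $n^{O(1)}\log\log(1/\epsilon)$ arithmetic operations. Since the terms stay bounded, the conclusion concerns rank, and not merely border rank.

\medskip\noindent
{\bf Comparison to previous works.} Surjectivity of the Jacobian at some point is the classical Terracini criterion behind the generic rank results \cite{Str83,Lic85,AOP09}. It yields an open set of tensors of low rank, and says nothing about tensors outside that set. A null start places the origin inside the open set, and scaling then covers the whole space. Gauss--Newton methods have long been used to fit \eqref{eq:cp} numerically \cite{Paa97}. However, we know of no earlier polynomial time method that provably reaches $(1/3+o(1))n^2$ terms, even for generic $n\times n\times n$ tensors.

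\subsection{The maximum rank of symmetric tensors}

\begin{theorem}[Maximum Waring rank]\label{thm:sym}
Fix $d\ge3$. Then, as $n\to\infty$,
\[
\Smax(n,d)=\frac{n^{d-1}}{d!}+\Theta(n^{d-2}).
\]
If $6$ divides $n$, then $\Smax(n,3)\le n^2/6+13n$.
\end{theorem}

The proof, in Appendix~\ref{app:sym}, uses the same three steps with a symmetric initialization. For fixed $d$, the bounds of \cite{Jel14,BD17} are asymptotically $d$ times this value, and the bound of \cite{BT15} is twice this value.

\subsection{Tensors of growing order}\label{sec:order}

When $d$ is large, different null starts apply. Write $n^{\times d}$ for the format $n\times\dots\times n$ of order $d$. In this subsection all implicit constants are absolute.

\begin{theorem}[Growing order]\label{thm:order}
Let $n\ge2$ and $\delta=d(n-1)+1$.
\begin{enumerate}
\item[(i)] For $d\ge4$, we have $\Rmax(n^{\times d})\le\bigl(1+O(\frac{\log d}{d})\bigr)\,n^d/\delta$.
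\item[(ii)] For $d\ge3$ and $N=\binom{n+d-1}{d}$, we have $\Smax(n,d)\le(d+2)(N/\delta+\delta)$.
\end{enumerate}
\end{theorem}

Together with the previous theorems, this answers the question of the introduction uniformly in the order. Both statements are proved in Appendix~\ref{app:order}.

\begin{corollary}\label{cor}
Let $n\ge2$ and $d\ge3$. The ratio $\Rmax(n^{\times d})/\Rgen(n^{\times d})$ tends to $1$ as $n+d\to\infty$. The ratio $\Smax(n,d)/\Sgen(n,d)$ tends to $1$ as $n\to\infty$, uniformly in $d$. For fixed $n\ge4$, its upper limit as $d\to\infty$ is at most $n/(n-1)$.
\end{corollary}

\section{Theorems \ref{thm:main} and \ref{thm:alg}: proof outline and key lemmas}\label{sec:proof}

The proof has three parts. First, the iteration converges to an exact solution from any sufficiently magnified null start. Second, a single block can be tiled, with no overlap, by subspaces of the kind that the Jacobian produces. Third, at the initialization \eqref{eq:init} the Jacobian contains a block diagonal matrix, and each diagonal block is a random instance of such a tiling.

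\begin{lemma}[convergence from a null start]\label{lem:GN}
Let $F$ be a homogeneous polynomial map of degree $d$ between finite dimensional inner product spaces over $\F$, and let $Z_0$ be a null start. Put $\sigma=\sigma_{\min}(J(Z_0))$, and let $L\ge\sigma/2$ be a Lipschitz constant of $J$ on the unit ball around $Z_0$. Let $b$ be arbitrary, and let $\lambda>0$ satisfy $\lambda^d\ge8L\|b\|/\sigma^2$. Then the iterates \eqref{eq:GN} started at $\lambda Z_0$ stay within distance $\lambda$ of that point, converge to a solution of $F(Z)=b$, and satisfy
\[
\|F(Z_t)-b\|\le4^{\,1-2^t}\|b\|.
\]
In particular, $F$ is surjective.
\end{lemma}

For the second lemma, a \emph{fiber space in direction $l$} of $\F^{m_1}\otimes\dots\otimes\F^{m_j}$ is a subspace
\[
x_1\otimes\dots\otimes x_{l-1}\otimes\F^{m_l}\otimes x_{l+1}\otimes\dots\otimes x_j,
\]
where the $x_i$ are fixed nonzero vectors. Its dimension is $m_l$.

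\begin{lemma}[tiling of a block]\label{lem:tile}
With the parameters \eqref{eq:params}, the space $\F^{m_1}\otimes\dots\otimes\F^{m_d}$ is a direct sum of $dk$ fiber spaces, $k$ in each direction.
\end{lemma}

\begin{lemma}[the initialization is a null start]\label{lem:null}
Let $F=\PO\Phi$ and let $Z_0$ be drawn as in \eqref{eq:init}. Then $F(Z_0)=0$. With probability at least $1-1/s$, the map $J(Z_0)$ is surjective and $\sigma_{\min}(J(Z_0))\ge(QH^{d-1})^{1-Q}$.
\end{lemma}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n=s\mu$ with $s\ge d$. By Lemma~\ref{lem:null}, $F=\PO\Phi$ has a null start. By Lemma~\ref{lem:GN}, for every $T$ there is a $Z$ with $r_1$ terms such that $T-\Phi(Z)$ vanishes on $\Omega$. Patching shows that $T$ has rank at most $r_1+r_2$, and \eqref{eq:r1} and \eqref{eq:r2} give the upper bound. For general $n$, pad with zeros to the next multiple of $\mu$. A decomposition of the padded tensor restricts to one of $T$, and the bound changes by $O(n^{d-2})$.

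With $P=p_1+\dots+p_d$, the lower bound follows from \eqref{eq:lower} and
\[
\frac{p_1\cdots p_d\,n^d}{Pn-d+1}\ge\frac{p_1\cdots p_d}{P}\,n^{d-1}\Bigl(1+\frac{d-1}{Pn}\Bigr).
\]
For the format $n\times n\times n$ with $n=6s$ and $s\ge3$, we get $r_1+r_2=12s(s-1)+108s=n^2/3+16n$. For $s\le2$, this number exceeds the trivial bound $n^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Condition on the event of Lemma~\ref{lem:null}, which does not involve $T$. Since $Q$ is a constant and $H=n^{O(1)}$, we have $\sigma\ge n^{-O(1)}$. The map $F$ has $n^{O(1)}$ inputs and outputs, and each output is a sum of $r_1$ monomials of degree $d$. The entries of $Z_0$ are at most $H$. Hence the first and second derivatives of $F$ are $n^{O(1)}$ on the unit ball around $Z_0$, and we may take $L=n^{O(1)}$.

Choose $c$ so that $n^c\ge8L/\sigma^2$. As $\|b\|\le\|T\|$, Lemma~\ref{lem:GN} applies with the $\lambda$ of the algorithm. The error bound follows because $T-\hat T_t=b-F(Z_t)$. Every factor in $Z_t$ has norm at most $\lambda(\|Z_0\|+1)$, so every term of $\Phi(Z_t)$ has norm $n^{O(1)}\|T\|$. The patching terms have norm at most $\|T-\Phi(Z_t)\|$, and they converge because $Z_t$ does.
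\end{proof}

\subsection{Proofs of Lemmas \ref{lem:GN}, \ref{lem:tile} and \ref{lem:null}}

The first proof follows the two estimates in \cite[Section~4]{ZN22}: the step is bounded by the residual, and the new residual by the square of the step. Convergence results of this type for pseudoinverse Newton steps go back to Ben-Israel \cite{Ben66}.

\begin{proof}[Proof of Lemma~\ref{lem:GN}]
We have $F(\lambda Y)=\lambda^dF(Y)$ and $J(\lambda Y)=\lambda^{d-1}J(Y)$. Thus the iterates are $\lambda$ times those obtained from $Z_0$ with target $b/\lambda^d$, and we may assume $\lambda=1$.

Put $\varepsilon_t=\|F(Z_t)-b\|$ and $\gamma=2L/\sigma^2$. Since $F(Z_0)=0$, we have $\varepsilon_0=\|b\|$ and $\gamma\varepsilon_0\le1/4$. We prove by induction that
\begin{equation}\label{eq:ind}
\varepsilon_t\le4^{-t}\varepsilon_0,\qquad \|Z_t-Z_0\|\le\frac2\sigma\sum_{i<t}4^{-i}\varepsilon_0 .
\end{equation}
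For every $t$, the last expression is at most $8\varepsilon_0/(3\sigma)\le\sigma/(3L)<1$.

Assume \eqref{eq:ind} for $t$. Then $\|J(Z_t)-J(Z_0)\|\le\sigma/3$, so $J(Z_t)$ is surjective with $\sigma_{\min}(J(Z_t))\ge\sigma/2$. The linearized equation is therefore solved exactly, and its minimal norm solution satisfies
\[
\|\Delta_t\|=\|J(Z_t)^\dagger(b-F(Z_t))\|\le2\varepsilon_t/\sigma .
\]
This gives the second part of \eqref{eq:ind} for $t+1$. The segment from $Z_t$ to $Z_{t+1}$ thus lies in the unit ball, and
\[
\varepsilon_{t+1}=\|F(Z_t+\Delta_t)-F(Z_t)-J(Z_t)\Delta_t\|\le\tfrac L2\|\Delta_t\|^2\le\gamma\varepsilon_t^2\le\varepsilon_t/4 .
\]
This completes the induction. The steps are summable, so $Z_t$ converges, and the limit solves $F(Z)=b$. Finally, $\varepsilon_{t+1}\le\gamma\varepsilon_t^2$ gives $\varepsilon_t\le(\gamma\varepsilon_0)^{2^t-1}\varepsilon_0$.
\end{proof}

The next proof specializes fiber spaces to layers, a technique of Abo, Ottaviani and Peterson \cite{AOP09}.

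\begin{proof}[Proof of Lemma~\ref{lem:tile}]
Put $M=m_1+\dots+m_d$ and $V_j=\F^{m_1}\otimes\dots\otimes\F^{m_j}$. For $3\le j\le d$, the number $k_j=m_1\cdots m_j/M$ is an integer. We show by induction on $j$ that $V_j$ contains $k_j$ fiber spaces in each of its $j$ directions whose sum is direct. For $j=d$, this sum has dimension $kM=Q$, which proves the lemma.

Split $V_j$ into the layers $V_{j-1}\otimes e_i$, $i\in[m_j]$. We first place the fiber spaces of directions $1,\dots,j-1$, each inside one layer.
\begin{itemize}
\item For $j\ge4$, put a copy of the configuration for $j-1$ in every layer. This gives $k_{j-1}m_j=k_j$ spaces in each direction.
\item For $j=3$, take $m_1m_3/(m_1+m_2)$ of the layers, and put $m_2(m_1+m_2)/M$ distinct coordinate fiber spaces of direction $1$ in each. In each of the other $m_2m_3/(m_1+m_2)$ layers, put $m_1(m_1+m_2)/M$ distinct coordinate fiber spaces of direction $2$. All four numbers are integers by the choice of $\mu$. The spaces fit in their layers because $m_1+m_2\le M$. This gives $k_3$ spaces in each of the two directions.
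\end{itemize}
In both cases the sum so far is direct. It has the form $\bigoplus_iS_i\otimes e_i$, where
\[
\dim S_i=\frac{m_1\cdots m_{j-1}(m_1+\dots+m_{j-1})}{M},\qquad
\operatorname{codim}_{V_{j-1}}S_i=\frac{m_1\cdots m_{j-1}(m_j+\dots+m_d)}{M}\ge k_j .
\]

Given finitely many proper subspaces of $V_{j-1}$, some rank-one tensor avoids all of them. Indeed, choose for each subspace a nonzero functional that vanishes on it. On rank-one tensors these functionals are nonzero polynomials in the factors, so their product is nonzero. We can therefore choose rank-one tensors $y_1,\dots,y_{k_j}\in V_{j-1}$, one at a time, that are linearly independent modulo each $S_i$. Take the spaces $y_h\otimes\F^{m_j}$ in direction $j$. The total sum is direct, as one checks in each layer separately.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:null}]
The term \eqref{eq:init} is supported on the blocks $(u_1,\dots,u_{d-1},u_j)$ with $j\in[d-1]$. None of them is regular, so $F(Z_0)=0$.

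Fix a term with tuple $u$, a mode $l$, and a segment $w\notin\{u_1,\dots,u_{d-1}\}$. Perturb the $l$-th factor of this term by $z^{[w]}$, where $z\in\F^{m_l}$. We compute the image of this perturbation under $J(Z_0)$.
\begin{itemize}
\item If $l=d$, the image is supported on the block $(u_1,\dots,u_{d-1},w)$, where it equals $a_1\otimes\dots\otimes a_{d-1}\otimes z$.
\item If $l<d$, then before applying $\PO$ the image is supported on the blocks
\[
(u_1,\dots,u_{l-1},w,u_{l+1},\dots,u_{d-1},u_j),\qquad j\in[d-1].
\]
Only $j=l$ gives a regular block. There the image equals
\[
a_1\otimes\dots\otimes a_{l-1}\otimes z\otimes a_{l+1}\otimes\dots\otimes a_{d-1}\otimes c_l .
\]
\end{itemize}
In each case, as $z$ varies we obtain a fiber space in direction $l$ inside a single regular block.

Conversely, fix a regular block $v$. It is reached in direction $d$ from the tuple $(v_1,\dots,v_{d-1})$, with $w=v_d$. It is reached in direction $l<d$ from the same tuple with $v_l$ replaced by $v_d$, with $w=v_l$. Hence the block receives exactly $k$ fiber spaces in each direction. The columns of $J(Z_0)$ considered above thus form a block diagonal matrix, with one $Q\times Q$ matrix $A_v$ for each regular block $v$.

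The $d$ tuples that serve the block $v$ are distinct, because $v_1,\dots,v_d$ are distinct. So its $dk$ fiber spaces come from $dk$ different terms, and the vectors defining them are separate variables. By Lemma~\ref{lem:tile}, $\det A_v$ is a nonzero polynomial in these variables. Its degree is $(d-1)Q$. By the Schwartz--Zippel lemma \cite{Sch80}, it vanishes with probability at most $(d-1)Q/H$. There are at most $s^d$ blocks, so with probability at least $1-1/s$ all the $A_v$ are invertible.

On this event $J(Z_0)$ is surjective. The entries of $A_v$ are integers of size at most $H^{d-1}$, so
\[
\sigma_{\min}(A_v)\ge\frac{|\det A_v|}{\|A_v\|^{Q-1}}\ge(QH^{d-1})^{1-Q}.
\]
Restoring the other columns of $J(Z_0)$ cannot decrease $\sigma_{\min}$.
\end{proof}

\section{Discussion and future work}

We determined the leading term of the maximum rank of tensors and of forms of fixed order, and the size of the second term. The minimal norm Gauss--Newton step converts a single linear algebra statement, the existence of a null start, into a decomposition of every tensor.

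Several questions remain. We have shown that $\Rmax(n,n,n)-\Rgen(n,n,n)=O(n)$, but we do not know whether this difference is unbounded. For complex forms of large degree, the ratio $n/(n-1)$ in Corollary~\ref{cor} is the true limit when $n=2,3$ \cite{DeP16}, and it may or may not be sharp for $n\ge4$. Our argument relies on making the residual small relative to the starting point, so it gives nothing over a fixed finite field. Finally, the exponent in our bound on the norms of the terms is large, and we have not tested \GNTD{} numerically. A well conditioned null start would be the first step toward a practical method.

\appendix

\section{Proof of Theorem~\ref{thm:sym} (symmetric tensors)}\label{app:sym}

Identify a symmetric tensor $T$ with the form $\sum T_{i_1\dots i_d}x_{i_1}\cdots x_{i_d}$, so that $z^{\otimes d}$ corresponds to $(z^\top x)^d$. Take $p_1=\dots=p_d=1$. Then all $m_l$ equal $m=2d$, and $k=m^{d-1}/d$. As before, padding lets us assume $n=sm$ with $s\ge d$.

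Let $\Phi(Z)=\sum_iz_i^{\otimes d}$, and let $F(Z)$ be the list of the blocks of $\Phi(Z)$ with $v_1<\dots<v_d$. By symmetry, these blocks determine all entries in $\Omega$.

\medskip\noindent
{\bf A null start.} For each subset $u\subset[s]$ of size $d-1$, take $k$ vectors of the form
\[
z=\sum_{j\in u}a_j^{[j]},\qquad a_j\in\F^m,
\]
each with its own $a_j$. Such a vector meets only $d-1$ segments, so $z^{\otimes d}$ vanishes on $\Omega$. Hence $F(Z_0)=0$.

Perturb $z$ by $y^{[w]}$, where $w\notin u$. The derivative of $z^{\otimes d}$ meets only one increasing block, namely $\{v_1<\dots<v_d\}=u\cup\{w\}$. If $w=v_l$, its value there is
\[
a_{v_1}\otimes\dots\otimes a_{v_{l-1}}\otimes y\otimes a_{v_{l+1}}\otimes\dots\otimes a_{v_d}.
\]
Thus block $v$ receives $k$ fiber spaces in direction $l$, from the subset $\{v_1,\dots,v_d\}\setminus\{v_l\}$. These $d$ subsets are distinct. As in the proof of Lemma~\ref{lem:null}, the corresponding columns of the Jacobian form a block diagonal matrix, and by Lemma~\ref{lem:tile} each diagonal block has a determinant that is a nonzero polynomial. Choosing the $a_j$ outside the zero sets of these finitely many polynomials gives a null start.

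By Lemma~\ref{lem:GN}, every symmetric $T$ agrees on $\Omega$ with a sum of
\[
k\binom{s}{d-1}\le\frac{m^{d-1}}{d}\cdot\frac{s^{d-1}}{(d-1)!}=\frac{n^{d-1}}{d!}
\]
$d$-th powers.

\medskip\noindent
{\bf Patching.} The difference is a form in which every monomial contains two variables, possibly equal, from one segment. Since $d\ge3$, each monomial has a third factor that can be split off. So the difference equals $\sum_\nu\nu\,\ell_\nu$. Here the $\ell_\nu$ are linear forms, and $\nu$ runs over the monomials of degree $d-1$ that contain two variables from one segment. There are at most $s\binom{m+1}{2}n^{d-3}$ such monomials.

Each $\nu\,\ell_\nu$ is a product of $d$ linear forms. It has Waring rank at most $2^{d-1}$, by the polarization identity
\[
\ell_1\cdots\ell_d=\frac1{2^{d-1}d!}\sum_{\epsilon_2,\dots,\epsilon_d=\pm1}\epsilon_2\cdots\epsilon_d\,(\ell_1+\epsilon_2\ell_2+\dots+\epsilon_d\ell_d)^d .
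\]
Therefore
\[
\Smax(n,d)\le k\binom s{d-1}+2^{d-1}s\binom{m+1}{2}n^{d-3}\le\frac{n^{d-1}}{d!}+O(n^{d-2}).
\]
For $d=3$ and $n=6s$, the middle expression is $6s(s-1)+84s=n^2/6+13n$. When $s\le2$ the set $\Omega$ is empty, and patching alone gives this bound. The lower bound follows from \eqref{eq:lower}, since $\frac1n\binom{n+d-1}{d}\ge\frac{n^{d-1}}{d!}\bigl(1+\binom d2/n\bigr)$. \qed

\section{Proof of Theorem~\ref{thm:order} and Corollary~\ref{cor} (growing order)}\label{app:order}

We need the following lemma. It is the stationarity argument of \AA dlandsvik \cite{Adl88}, in the form developed by Blomenhofer and Casarotti \cite{BC23}. We include a proof for completeness.

\begin{lemma}\label{lem:span}
Let $G$ be a product of complex general linear groups, and let $V$ be an irreducible polynomial representation of $G$ of dimension $N$. Let $W\subseteq V$ be a subspace of dimension $\delta\ge1$. Then for some $K\le N/\delta+\delta$ there are real $g_1,\dots,g_K\in G$ with $g_1W+\dots+g_KW=V$.
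\end{lemma}

\begin{proof}
For a tuple $g=(g_1,\dots,g_j)$ put $S(g)=\sum_ig_iW$. Let $f(j)$ be the largest dimension of $S(g)$. It is attained on a dense Zariski open set $U_j\subseteq G^j$, which contains real points. Call a tuple generic if each of its subtuples attains the largest dimension. For a generic tuple $(g_0,g_1,\dots,g_j)$,
\[
\dim\bigl(g_0W\cap S(g_1,\dots,g_j)\bigr)=\alpha_j:=f(j)+\delta-f(j+1).
\]
In particular, $0=\alpha_0\le\alpha_1\le\dots\le\delta$.

We claim that $\alpha_j=\alpha_{j+1}>0$ implies $f(j)=N$. Take a generic tuple $(g_0,g,g')$ with $g,g'\in G^j$. Pass from $g$ to $g'$ by replacing one entry at a time. Two consecutive intersections with $g_0W$ have dimension $\alpha_j$. Both lie in the intersection defined by the union of the two tuples, which has dimension $\alpha_{j+1}=\alpha_j$. So they coincide, and hence $g_0W\cap S(g)=g_0W\cap S(g')$.

Fix $g_0$, $g$ and a nonzero vector $x$ in this intersection. Then $x\in S(g')$ for a dense set of $g'$. This is a closed condition on $U_j$, so it holds on all of $U_j$. The set $U_j$ is invariant under left multiplication by $G$. Thus each such $S(g')$ contains the orbit $Gx$, which spans $V$ by irreducibility. This proves the claim.

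Let $j_0$ be the first index with $\alpha_{j_0}>0$. Then $j_0\delta=f(j_0)\le N$. The $\delta+1$ numbers $\alpha_{j_0},\dots,\alpha_{j_0+\delta}$ lie in $[\delta]$, so two consecutive ones are equal. By the claim, $f(K)=N$ for some $K<j_0+\delta$.
\end{proof}

In both applications below, $W$ and the $g_i$ are real, so the spanning statement also holds over $\mathbb R$.

\begin{proof}[Proof of Theorem~\ref{thm:order}]
(i) Put $q=\lceil\log_2d\rceil$, $d'=d-q\ge2$ and $\delta'=d'(n-1)+1$. Let $W\subseteq(\mathbb C^n)^{\otimes d'}$ be the sum of the $d'$ fiber spaces through $e_1^{\otimes d'}$. Its dimension is $\delta'$. Apply Lemma~\ref{lem:span} with $G=GL_n^{d'}$. We obtain real rank-one tensors $y_1,\dots,y_K$, with $K\le n^{d'}/\delta'+\delta'$, whose fiber spaces together span $(\F^n)^{\otimes d'}$.

For each $h\in[K]$, take the $n^q$ terms $e_{i_1}\otimes\dots\otimes e_{i_q}\otimes y_h$, and the single term $-\mathbf 1^{\otimes q}\otimes y_h$, where $\mathbf 1=\sum_ie_i$. These terms sum to zero. Perturbing the last $d'$ factors shows that the Jacobian of $\Phi$ is surjective. So this is a null start for $F=\Phi$, and Lemma~\ref{lem:GN} gives
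\[
\Rmax(n^{\times d})\le(n^q+1)K\le\frac{n^d}{\delta}\,(1+n^{-q})\,\frac{\delta}{\delta'}\,\Bigl(1+\frac{\delta'^2}{n^{d'}}\Bigr).
\]
Here $n^{-q}\le1/d$, $\delta/\delta'\le d/d'=1+O(\frac{\log d}{d})$, and $\delta'^2/n^{d'}\le d'^2\,2^{2-d'}=O(1/d)$.

(ii) Let $\ell_i=x_1+ix_2$ for $i=0,\dots,d+1$. A finite difference of order $d+1$ annihilates polynomials of degree $d$, so
\[
\sum_{i=0}^{d+1}\omega_i\,\ell_i^d=0,\qquad\omega_i=(-1)^i\binom{d+1}{i}.
\]
The powers $\ell_i^{d-1}$ span all binary forms of degree $d-1$. Hence the range $W$ of the Jacobian of this sum is spanned by their products with $x_1,\dots,x_n$. Its dimension is $(d+1)+d(n-2)=\delta$.

Apply Lemma~\ref{lem:span} to the action of $GL_n$ on forms of degree $d$. The linear forms $g_h\ell_i$ are then a null start for the map $(\ell_{h,i})\mapsto\sum_{h,i}\omega_i\ell_{h,i}^d$. This map has $(d+2)K$ terms, and it is surjective by Lemma~\ref{lem:GN}.
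\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By \eqref{eq:lower} and Theorem~\ref{thm:order}(i), the first ratio is $1+O(\frac{\log d}{d})$ uniformly in $n$, for $d\ge4$. For each of the finitely many $d$ below a given threshold, it tends to $1$ as $n\to\infty$ by Theorem~\ref{thm:main}. This proves the first statement.

By \eqref{eq:lower} and Theorem~\ref{thm:order}(ii),
\[
\frac{\Smax(n,d)}{\Sgen(n,d)}\le\frac{d+2}{d}\cdot\frac{n}{n-1}+\frac{2d^2n^2}{N}.
\]
For fixed $n\ge4$ we have $N\ge\binom{d+3}{3}$, so the right hand side tends to $n/(n-1)$ as $d\to\infty$. For $n\ge6$ and $d\ge5$ we have $N\ge\binom{n+d-1}{5}$, so it is $1+O(1/d+1/n)$. Bounded $d$ is covered by Theorem~\ref{thm:sym}.
\end{proof}

\end{document}
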